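# Haldane's expansion for the Sine$_\beta$ process

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\beta>0$ and $n\ge2$ we prove a complete large-distance expansion of the $n$-point correlation function of Sine$_\beta$. It contains every harmonic predicted by Haldane's theory, with explicit amplitudes, and its error is uniform in the configuration. The same proof gives Fisher–Hartwig asymptotics for the circular $\beta$-ensemble with arbitrary integrable complex root and jump exponents. The main step is a tilted loop equation that closes exactly and forms a Knizhnik–Zamolodchikov system.

## 1. Introduction

Put $\kappa=\beta/2$. The circular $\beta$-ensemble consists of $N$ points $\zeta_a$ on the unit circle $\mathbb T$. Its density with respect to Haar measure is
$$Z_N^{-1}\prod_{a<a'}|\zeta_a-\zeta_{a'}|^\beta,\qquad Z_N=\frac{\Gamma(1+\kappa N)}{\Gamma(1+\kappa)^N}.$$
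The points $N\arg\zeta_a/2\pi$ converge in law to the Sine$_\beta$ process of unit intensity [KS, VV]. Its correlation functions $\rho_n$ are continuous [AN].

Haldane's theory of one-dimensional quantum fluids [H], applied to the log-gas by Forrester [F1], predicts the behaviour of $\rho_n$ at large distances. For example, $\rho_2(x,0)$ should consist of a non-oscillating part and harmonics $x^{-4k^2/\beta}\cos 2\pi kx$, each with corrections in powers of $1/x$. Gangardt and Kamenev [GK] predicted the amplitudes by the replica method.

### Previous results

- For $\beta=1,2,4$ there are determinantal or Pfaffian formulas. For even $\beta$, Forrester obtained the expansion of $\rho_2$ from integral formulas [F2, Ch. 13]. Exact formulas for rational $\beta$ are due to Ha [Ha] and Okounkov [O].
- For general $\beta$, Qu and Valkó [QV] proved decay bounds for $\rho_2-1$. Dumaz and Malvy [DM] proved polynomial decay of averaged truncated correlations of every order.
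- Assiotis [A] found the leading term of $\rho_2-1$ for all $\beta$. He states as open both the complete expansion of $\rho_2$ and precise pointwise asymptotics of the higher correlations.
- Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] proved the general-$\beta$ Fisher–Hartwig formula, conjectured by Forrester and Frankel [FF], for real root exponents. They also treat real exponential weights of the argument, and oscillatory jumps near zero. They announce an unpublished manuscript on correlation expansions derived from these estimates, which we have not seen.

### New results

We settle both problems stated in [A]. Let
$$\Lambda=\Big\{m\in\mathbb Z^n:\sum_j m_j=0\Big\},\qquad x_{jk}=x_j-x_k,\qquad \Delta(x)=\min_{j<k}|x_{jk}|,$$
and let $|m|$ be the Euclidean norm. Define $\mathsf a_0=1$ and, for $k\ge1$,
$$\mathsf a_{\pm k}=\prod_{l=1}^k\frac{\Gamma(1+2l/\beta)}{\Gamma(1-2(l-1)/\beta)}.$$

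**Theorem 1.** *Let $\beta>0$ and $n\ge2$. For $m\in\Lambda$ and $\ell\ge0$ there are homogeneous polynomials $R_{m,\ell}$ of degree $\ell$ in the variables $1/x_{jk}$, with $R_{m,0}=1$, such that for every $A>0$*
$$\rho_n(x)=\sum_{2|m|^2/\beta+\ell<A}\ \prod_{j}\mathsf a_{m_j}e^{2\pi im_jx_j}\prod_{j<k}|2\pi x_{jk}|^{4m_jm_k/\beta}\,R_{m,\ell}(x)+O\big(\Delta(x)^{-A}\big),$$
*uniformly over $x_1<\dots<x_n$ with $\Delta(x)\ge1$.*

The distances need not be comparable with each other. Section 7 gives a recursion for the $R_{m,\ell}$. For $n=2$ and $x\to+\infty$ it yields
$$\rho_2(x,0)\sim1-\frac1{\pi^2\beta x^2}+\dots+\sum_{k\ge1}\frac{2\mathsf a_k^2}{(2\pi x)^{4k^2/\beta}}\Big[\cos2\pi kx-\frac{4k}{\pi\beta x}\Big(1-\frac{2k^2}\beta\Big)\sin2\pi kx+\dots\Big].\tag{1.1}$$
This proves the prediction of [GK] and agrees with the classical formulas at $\beta=1,2,4$. For irrational $\beta$ every harmonic is present.

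For the second result let $X(z)=\prod_a(1-z\bar\zeta_a)$. Write $X^p\overline X^{\,q}=\exp(p\log X+q\,\overline{\log X})$, where $\log X$ is analytic in the disc and vanishes at $0$. For scalars with $\operatorname{Re}(p+q)>-1$ put
$$\mu_k(p,q)=\frac{\Gamma(1+\kappa k)\Gamma(1+\kappa k+p+q)}{\Gamma(1+\kappa k+p)\Gamma(1+\kappa k+q)},\qquad \mathsf c(p,q)=\lim_{N\to\infty}N^{-pq/\kappa}\prod_{k=1}^{N-1}\mu_k(p,q),$$
and $\mathsf M=\mu_0\mathsf c$. The limit exists and is holomorphic because $\mu_k=1+pq/(\kappa k)+O(k^{-2})$. Let
$$\mathcal D=\{(p,q)\in\mathbb C^n\times\mathbb C^n:\operatorname{Re}(p_j+q_j)>-1\ \forall j\},\qquad \mathcal T=\{t_1<\dots<t_n<t_1+2\pi\}.$$
Set $u_j=e^{it_j}$, $p^m=p-m$, $q^m=q+m$, and
$$\sigma_m=\frac1\kappa\sum_jp_j^mq_j^m,\qquad \mathcal E_m(t)=e^{iNm\cdot t}\prod_{j\ne k}(1-u_j\bar u_k)^{-p_j^mq_k^m/\kappa}.$$

**Theorem 2.** *Let $\beta>0$, $(p,q)\in\mathcal D$ and $\sigma_*=\max_{m\in\Lambda}\operatorname{Re}\sigma_m$. Locally uniformly in $t\in\mathcal T$,*
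$$\mathbb E\prod_jX(u_j)^{p_j}\overline{X(u_j)}^{\,q_j}=\sum_{\operatorname{Re}\sigma_m>\sigma_*-1}N^{\sigma_m}\mathcal E_m(t)\prod_j\mathsf M(p^m_j,q^m_j)+O(N^{\sigma_*-1}).$$

This covers all root and jump exponents for which the symbol is integrable. At $\beta=2$ the sum over $m$ is the Basor–Tracy formula [BT], proved by Deift, Its and Krasovsky [DIK]. We do not treat an additional smooth factor in the symbol.

### Method

Bourgade, Sodin and Zeitouni [BSZ], following Johansson [J], compute exponential moments of the logarithmic potential of Sine$_\beta$ from the loop equation under the tilted measure. Their error is small only far from the real axis, where the harmonics are invisible.

We use their idea with complex tilts placed on the spectrum itself. Inserting Dirichlet weights into the Stieltjes transform makes the tilted loop equation close exactly (Section 3). After an a priori bound (Section 4), we solve it to all orders (Section 5). The interpolation argument of [BSZ] then identifies the constants (Section 6).

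Several other ideas have precedents. The expression of correlations through the law of the phase, and the case $n=2$ of (7.1), appear in [LQVV]; see also [QV]. Uniform decay of Fourier modes and a first-order diagonalization are used for $n=2$ in [A]. Recursion in $N$ followed by continuation in the exponents is used in [CMNN]. The link between Selberg-type integrals and Knizhnik–Zamolodchikov (KZ) equations is classical [SV].

## 2. The weighted ensemble

Let $(w_a)$ be Dirichlet$(\kappa,\dots,\kappa)$ and independent of the particles. Define
$$g(z)=\sum_a\frac{w_a}{1-z\bar\zeta_a},\qquad P=gX,\qquad Q=P-X,\qquad b=\frac QP=1-\frac1g.$$
We have $\operatorname{Re}g>\frac12$ in the disc and $\operatorname{Re}g=\frac12$ on $\mathbb T$. So $b$ is a Blaschke product of degree $N$ with $b(0)=0$. Its denominator $P$ has no zeros in the closed disc, and $P(0)=1$. We take $\log P(0)=0$. For $u\in\mathbb T$,
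$$X=P(1-b),\qquad Q(u)=\eta u^N\overline{P(u)},\qquad |P(u)|\le2^N,\qquad|\operatorname{Im}\log P(u)|\le\pi N,\tag{2.1}$$
where $\eta=-\prod_a(-\bar\zeta_a)$.

Write $b(e^{it})=e^{i\psi(t)}$. Then $\psi'\ge1$, the particles are the solutions of $b=1$, and $\psi'=1/w_a$ at $\zeta_a$.

The function $b(z)/z$ is the Schur function of $\sum w_a\delta_{\zeta_a}$. Killip and Nenciu [KN, Prop. 4.2] found the law of its Schur parameters. With the parameters numbered backwards, their theorem says that the ensembles of all sizes can be realized by $b^{(1)}=\alpha_0z$, $P^{(1)}=1$ and
$$b^{(N+1)}=z\,\frac{\alpha_N+b^{(N)}}{1+\bar\alpha_Nb^{(N)}},\qquad P^{(N+1)}=P^{(N)}\big(1+\bar\alpha_Nb^{(N)}\big).\tag{2.2}$$
Here the $\alpha_k$ are independent and rotation invariant, $|\alpha_0|=1$, and $|\alpha_k|^2\sim\mathrm{Beta}(1,\kappa k)$ for $k\ge1$.

Rotating all the $\alpha_k$ shows that
$$(P,Q)\overset{\rm law}=(P,e^{ic}Q)\qquad(c\in\mathbb R).\tag{2.3}$$
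For fixed $u\in\mathbb T$ the variables $\bar\alpha_kb^{(k)}(u)$ are independent and distributed as $\alpha_k$. Gauss's hypergeometric sum then gives
$$\mathbb E(1+\alpha_k)^p(1+\bar\alpha_k)^q=\mu_k(p,q),\qquad \mathbb E\,P(u)^p\overline{P(u)}^{\,q}=\prod_{k=1}^{N-1}\mu_k(p,q).\tag{2.4}$$
The first identity holds for $\operatorname{Re}(p+q)>-1-\kappa k$.

Our basic objects are, with $b_j=b(u_j)$ and $m\in\Lambda$,
$$W=\prod_jP(u_j)^{p_j}\overline{P(u_j)}^{\,q_j},\qquad F_m=\mathbb E\Big[W\prod_jb_j^{m_j}\Big].$$
By (2.1),
$$F_m(p,q;t)=e^{iNm\cdot t}F_0(p^m,q^m;t).\tag{2.5}$$
Let $W_X$ be $W$ with $X$ in place of $P$.

Throughout, $(p,q)$ lies in a fixed compact set $\mathcal D_0\subset\mathcal D$. Constants may depend on $\beta,n,\mathcal D_0$ and on orders of approximation, but not on $N$ or $t$. In Sections 2–6 we write $\Delta=N\min_{j<k}|u_j-u_k|$.

**Lemma 3.** *There are $\varepsilon,C>0$ such that $\|W\|_{1+\varepsilon}\le C(N/\min|u_j-u_k|)^C$.*

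*Proof.* Choose $s\in(0,1)$ and $\varepsilon>0$ with $\operatorname{Re}(p_j+q_j)\ge-s$ and $(1+2\varepsilon)s<1$. Fix $N_0$. For $N\le N_0$, (2.1) gives $|W|\le C\prod_j|X(u_j)|^{-s}$. The joint density of the particles is bounded, and
$$\int_{\mathbb T}\prod_j|\zeta-u_j|^{-(1+2\varepsilon)s}|d\zeta|\le C\big(\min|u_j-u_k|\big)^{-n}.$$
This proves the bound for $N\le N_0$, even in $L^{1+2\varepsilon}$.

For $N>N_0$, the ratio $W^{(N)}/W^{(N_0)}$ has one factor for each $u_j$. Given $r$, if $N_0$ is large then (2.4) bounds the $L^r$ norm of each factor by $CN^C$. Hölder's inequality finishes the proof. ∎

Thus $F_m$ is continuous in $t$ and holomorphic in $(p,q)$. For $\Delta\ge1$ we have $\|W\|_{1+\varepsilon}\le CB$, where $B$ is a fixed power of $N$. **When $p=q=0$ we take $B=1$.**

## 3. The tilted loop equation

**Proposition 4.** *For any number of distinct points $u_j\in\mathbb T$, with $u_j\partial_{u_j}=-i\partial_{t_j}$,*
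$$u_j\partial_{u_j}F_m=Nm_jF_m+\frac1\kappa\sum_{k\ne j}\frac{p_j^mq_k^m(u_kF_{m+e_j-e_k}-u_jF_m)+q_j^mp_k^m(u_jF_{m-e_j+e_k}-u_kF_m)}{u_j-u_k}.\tag{3.1}$$
*Moreover, for $|z|<1$,*
$$\kappa\,\mathbb E\Big[W\frac{zP'(z)}{P(z)}\Big]=\sum_kq_k\,\mathbb E\Big[W\,\frac{u_kb(z)\bar b_k-z}{z-u_k}\Big].\tag{3.2}$$

*Proof.* By (2.5) it suffices to take $m=0$. By analytic continuation, applied to (3.1) in integrated form, we may assume $\operatorname{Re}(p_k+q_k)>3$ for all $k$. Then all integrands below are bounded for fixed $N$.

Write $w_a=\gamma_a/\sum_{a'}\gamma_{a'}$ with independent Gamma$(\kappa)$ variables $\gamma_a$. We have $\mathbb E[\gamma_a\partial_{\gamma_a}\Phi]=\mathbb E[(\gamma_a-\kappa)\Phi]$ and $\mathbb E[\gamma_a\mid w]=\kappa Nw_a$. So for $D=\sum_a h_a(\zeta)\gamma_a\partial_{\gamma_a}$ and $\Phi=\Phi(\zeta,w)$,
$$\mathbb E[D\Phi]=\kappa\,\mathbb E\Big[\Big(N\sum_a w_ah_a-\sum_a h_a\Big)\Phi\Big].$$
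Take $h_a=X(z)/(1-z\bar\zeta_a)$. Then $\sum w_ah_a=P(z)$ and $\sum h_a=NX(z)-zX'(z)$. Hence
$$\mathbb E[D\Phi]=\kappa\,\mathbb E\big[\big(zP'(z)-zQ'(z)+NQ(z)\big)\Phi\big].\tag{3.3}$$

Partial fractions give
$$Dg(u)=X(z)\Big[\frac{zg(z)-ug(u)}{z-u}-g(z)g(u)\Big].$$
Since $D$ annihilates $X$ and $\eta$, it follows that
$$DP(u)=DQ(u)=\mathcal K(z,u):=\frac{uP(u)Q(z)-zP(z)Q(u)}{z-u},$$
$$DW=W\sum_k\mathcal K(z,u_k)\Big(\frac{p_k}{P(u_k)}+\frac{q_k}{Q(u_k)}\Big).$$

Apply (3.3) to $\Phi=W/P(z)$, with $|z|<1$ or $z=u_j$, and to $\Phi=W/Q(z)$ with $z=u_j$. The kernel $\mathcal K$ is homogeneous of degree one in $Q$. By (2.3), every term of nonzero degree in $Q$ has mean zero. What remains is
$$\kappa\,\mathbb E\Big[W\frac{zP'(z)}{P(z)}\Big]=\sum_kq_k\,\mathbb E\frac{W\mathcal K(z,u_k)}{P(z)Q(u_k)},$$
$$\kappa\,\mathbb E\Big[W\Big(\frac{zQ'(z)}{Q(z)}-N\Big)\Big]=-\sum_kp_k\,\mathbb E\frac{W\mathcal K(z,u_k)}{Q(z)P(u_k)}.$$
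The first identity is (3.2).

At $z=u_j$, add $p_j$ times the first identity to $q_j$ times the second. By (2.1) the left side is $\kappa u_j\partial_{u_j}F_0$. On the right the two terms with $k=j$ cancel, and the others give (3.1). ∎

## 4. Decay of the Fourier modes

**Lemma 5.** *Fix $\nu\in\mathbb N$ and $A>0$. Let $N\ge N_0(\nu,A)$, $R\ge1$ and $u\in\mathbb T$. With probability at least $1-CR^{-A}$, there are $\nu$ particles within $CR/N$ of $u$ whose mutual distances are at least $1/(CRN)$.*

*Proof.* The gaps between particles are $s_a=\int_0^{2\pi}(\psi^{-1})'(2\pi a+c)\,dc$. By (2.3), for each $c$ the $N$ integrands have, as an unordered family, the law of the weights. Jensen's inequality gives
$$\mathbb E\sum_a s_a^{A+1}\le CN\,\mathbb Ew_1^{A+1}\le CN^{-A}.$$
By rotation invariance, a given arc of length $R/N$ is therefore empty with probability at most $\mathbb E\sum_a s_a\mathbf 1_{s_a\ge R/N}\le CR^{-A}$. If $R\le N/\nu$, apply this to $\nu$ such arcs, starting at $u$ and separated by gaps of length $R/N$.

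If $R>N/\nu$, every particle is within $CR/N$ of $u$. If no $\nu$ particles are $1/R$-separated, then some $\nu$ particles are the centres of discs of radius $1/R$ covering all the others. By Hadamard's inequality the joint density is at most $N^{\kappa N}/Z_N\le C^N$. So this event has probability at most $N^\nu C^N(C/R)^{N-\nu}$. Since $N<\nu R$, this is at most $CR^{-A}$ for large $N$. ∎

We say that a sequence on $\Lambda$ is $\mathcal O(\delta)$ if, for every $r$, its $m$-th entry is bounded by $C_r\delta(1+|m|)^{-r}$ for all $m$ and all $N\ge N_0(r)$.

**Proposition 6.** *Uniformly for $\Delta\ge1$, we have $F=\mathcal O(B)$.*

*Proof.* Let $y_j=\operatorname{Im}g(u_j)$. The map $y_j\mapsto b_j=1-(\frac12+iy_j)^{-1}$ is a diffeomorphism of $\mathbb R$ onto $\mathbb T\setminus\{1\}$. We first bound $\varphi(\xi)=\mathbb E[e^{i\xi\cdot y}\mid\zeta]$. We have
$$\xi\cdot y=\sum_aNw_af(\zeta_a),\qquad f(\zeta)=\frac1N\sum_j\xi_j\frac{\zeta+u_j}{2i(\zeta-u_j)}.$$
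The vector $(Nw_a)$ has the law of independent Gamma variables of shape $\kappa$ and mean one, conditioned on their sum being $N$. The density of that sum at $N$ is of order $N^{-1/2}$. Fourier inversion gives
$$|\varphi(\xi)|\le C\sqrt N\int_{\mathbb R}\prod_a\big(1+(f(\zeta_a)+s)^2/\kappa^2\big)^{-\kappa/2}ds.$$
Let $S$ be a set of $\nu$ indices. By Hölder's inequality, the product of the other $N-\nu$ factors has integral $O(N^{-1/2})$. Therefore
$$|\varphi(\xi)|\le C\sup_s\prod_{a\in S}(1+|f(\zeta_a)+s|)^{-\kappa}.\tag{4.1}$$

Let $|\xi|\ge1$ and choose $j$ with $|\xi_j|$ maximal. Take $S$ from Lemma 5, with $u=u_j$ and $R=|\xi|^{1/(6n)}$. The function $(f(\zeta)+s)\prod_l(\zeta-u_l)$ is a polynomial of degree at most $n$. Evaluate it at $u_j$ by Lagrange interpolation from any $S'\subset S$ of size $n+1$. Using $\Delta\ge1$, we get
$$\frac{|\xi_j|}N\le\sum_{a\in S'}|f(\zeta_a)+s|\,|\zeta_a-u_j|\prod_{l\ne j}\frac{|\zeta_a-u_l|}{|u_j-u_l|}\prod_{a'\in S'\setminus a}\frac{|u_j-\zeta_{a'}|}{|\zeta_a-\zeta_{a'}|}\le\frac{CR^{3n}}N\max_{a\in S'}|f(\zeta_a)+s|.$$
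So, for every $s$, all but at most $n$ indices in $S$ satisfy $|f(\zeta_a)+s|\ge c|\xi|^{1/2}$.

Since $\nu$ and $A$ are arbitrary, (4.1) shows that $\mathbb E|\varphi(\xi)|$ decays faster than any prescribed power of $|\xi|$, uniformly for large $N$. Hence, for each $r$ and $N\ge N_0(r)$, the conditional law of $y$ has a $C^r$ density whose norm $\mathcal N_r$ satisfies $\mathbb E\mathcal N_r\le C_r$.

Choose a smooth $\chi\ge0$, compactly supported in $(\mathbb T\setminus\{1\})^n$, whose average over simultaneous rotations is identically one. Such a function exists, because any $n$ points can be rotated to lie at angular distance at least $\pi/n$ from $1$. By (2.3), $F_m=\mathbb EJ$, where
$$J=W_X\,\mathbb E\Big[\chi(b_1,\dots,b_n)\prod_j(1-b_j)^{-p_j}(1-\bar b_j)^{-q_j}b_j^{m_j}\,\Big|\,\zeta\Big].$$
Integration by parts in the angles gives $|J|\le C|W_X|\mathcal N_r(1+|m|)^{-r}$. Trivially, $|J|\le C|W_X|\,\mathbb E[\chi\mid\zeta]$. Take the geometric mean of these bounds with weights $\theta=\varepsilon/(1+\varepsilon)$ and $1-\theta$. Hölder's inequality gives
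$$|F_m|\le C(1+|m|)^{-r\theta}\big(\mathbb E[|W_X|^{1+\varepsilon}\chi]\big)^{1/(1+\varepsilon)}.$$
On the support of $\chi$ we have $|W_X|\le C|W|$. Lemma 3 finishes the proof. ∎

Let $\rho_{n,N}$ be the correlation function of the points $N\arg\zeta_a/2\pi$.

**Corollary 7.** *For large $N$ and $\Delta>1$, with $t=2\pi x/N$,*
$$\mathbb EW_X=\sum_{m\in\Lambda}F_m\prod_j\mu_0(p_j^m,q_j^m),\qquad \rho_{n,N}(x)=\prod_{l=0}^{n-1}\Big(1+\frac l{\kappa N}\Big)\sum_{m\in\Lambda}F_m(0,0;t).\tag{4.2}$$

*Proof.* By (2.3) and Proposition 6, the complex measure $\mathbb E[W;(b_j)\in\cdot\,]$ on $\mathbb T^n$ has the continuous Haar density $\sum_\Lambda F_mb^{-m}$. The integrable function $(1-b)^p(1-\bar b)^q$ has $k$-th Fourier coefficient $(-1)^k\mu_0(p-k,q+k)$. This gives the first formula.

For the second, let $\phi$ be a test function supported in $\{\Delta>1\}$. Since $\psi'=1/w_a$ at $\zeta_a$, as $\delta\to0$ we have
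$$\int\phi(t)\prod_j\frac{\mathbf 1_{|\arg b_j|<\delta}}{2\delta}\,dt\longrightarrow\sum_{a_1,\dots,a_n}\phi(\arg\zeta_{a_1},\dots,\arg\zeta_{a_n})\,w_{a_1}\cdots w_{a_n}.$$
The convergence is bounded because $\psi'\ge1$. The expectation of the left side tends to $(2\pi)^{-n}\int\phi\sum_m F_m$. On the right the indices are distinct and the weights are independent of $\zeta$, with $\mathbb E[w_1\cdots w_n]=\prod_{l<n}\kappa/(\kappa N+l)$. Rescaling gives the formula. ∎

## 5. Solving the loop equation

### Flatness

Define operators on sequences indexed by $\mathbb Z^n$:
$$(J_j^+F)_m=q_j^mF_{m-e_j},\qquad(J_j^-F)_m=p_j^mF_{m+e_j},\qquad (J_j^0F)_m=(q_j^m-p_j^m)F_m.$$
They form $n$ commuting $\mathfrak{sl}_2$-triples: $[J_j^+,J_j^-]=J_j^0$ and $[J_j^0,J_j^\pm]=\pm2J_j^\pm$. With $t_{jk}=t_j-t_k$, equation (3.1) reads
$$\mathrm dF=(iNH+\Omega)F,\qquad H=\sum_j m_j\,\mathrm dt_j,\qquad\Omega=\frac i\kappa\sum_{j<k}r_{jk}\,\mathrm dt_{jk}.$$
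Here, with $s_j=p_j+q_j$,
$$r_{jk}=\tilde r_{jk}-\frac{s_js_k}4\,\frac{u_j+u_k}{u_j-u_k}+\frac{s_kJ_j^0-s_jJ_k^0}4,\qquad \tilde r_{jk}=\frac{u_jJ_j^+J_k^-+u_kJ_j^-J_k^++\frac14(u_j+u_k)J_j^0J_k^0}{u_j-u_k}.$$

We use the compatibility of the trigonometric KZ equations [EFK, TV]. It states that for any commuting $\mathfrak{sl}_2$-triples and constants $\kappa,\lambda$, the $n$ operators
$$\kappa u_j\partial_{u_j}-\lambda J_j^0-\sum_{k\ne j}\tilde r_{jk}$$
commute. On $\Lambda$ the operator $\sum_kJ_k^0$ is a scalar. So our system differs from this one, with $\lambda=\kappa N/2+\frac14\sum_k s_k$, by a closed scalar one-form. Hence the connection $\mathrm d-iNH-\Omega$ is flat for every value of $N$.

### Formal diagonalization

Let $\mathcal A$ be the algebra of finite sums $\sum_{r\in\Lambda}a_rT^r$, where $(T^rF)_m=F_{m+r}$ and $a_r$ is a polynomial in $m,p,q$. The term $r=0$ is the diagonal part.

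Put $c_{jk}=\cot(t_{jk}/2)$. Let $\mathcal R_\ell$ be the space of polynomials of degree at most $\ell$ in the $c_{jk}$, with coefficients in $\mathcal A$. Let $\mathcal M_\ell$ be the space of one-forms
$$\sum_{j<k}(S_{jk}+S_{jk}'c_{jk})\,\mathrm dt_{jk},\qquad S_{jk},S'_{jk}\in\mathcal R_\ell.$$
Then $\Omega\in\mathcal M_0$ and $\mathrm d\mathcal R_\ell\subset\mathcal M_\ell$. Multiplication by $\mathcal R_\ell$ on either side maps $\mathcal M_{\ell'}$ into $\mathcal M_{\ell+\ell'}$.

**Lemma 8.** *There are a formal series $L=1+\sum_{\ell\ge1}N^{-\ell}L_\ell$ with $L_\ell\in\mathcal R_\ell$, and closed diagonal forms $\omega_\ell\in\mathcal M_\ell$, such that*
$$\mathrm dL+L(iNH+\Omega)=\Big(iNH+\sum_{\ell\ge0}N^{-\ell}\omega_\ell\Big)L.$$
*The $m$-th entry of $iNH+\omega_0$ is $\mathrm d\log\mathcal E_m$.*

*Proof.* Suppose gauge transformations have brought the connection form to $\widetilde\Omega=iNH+\sum_\ell N^{-\ell}\Omega_\ell$, where $\Omega_\ell\in\mathcal M_\ell$ for all $\ell$ and $\Omega_\ell$ is diagonal for $\ell<k$. This holds for $k=0$.

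Write $\Omega_k=\sum_r\Omega_{k,r}T^r$, and note that $[T^r,H]=(r\cdot\mathrm dt)T^r$. The coefficient of $N^{1-k}$ in the flatness identity $\mathrm d\widetilde\Omega=\widetilde\Omega\wedge\widetilde\Omega$ is
$$\mathrm d\Omega_{k-1}=i\sum_{r\neq0}\Omega_{k,r}\wedge(r\cdot\mathrm dt)\,T^r,\qquad\Omega_{-1}=0.$$
The left side is diagonal and the right side is off-diagonal, so both vanish. Thus $\Omega_{k-1}$ is closed, and $\Omega_{k,r}=S_r\,r\cdot\mathrm dt$ for $r\ne0$. Evaluating on $\partial_{t_j}$ with $r_j\ne0$ shows that $S_r\in\mathcal R_{k+1}$.

Let $G=1+iN^{-k-1}\sum_{r\ne0}S_rT^r$. Then
$$[G,iNH]=-N^{-k}\sum_{r\ne0}\Omega_{k,r}T^r\in N^{-k}\mathcal M_k.$$
So the transformed form $\widetilde\Omega+(\mathrm dG+[G,\widetilde\Omega])G^{-1}$ satisfies the hypothesis for $k+1$, with the same lower-order terms. Let $L$ be the product of the successive $G$'s. The form $\omega_0$ is the diagonal part of $\Omega$, and the last assertion follows from (3.1). ∎

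### Asymptotic solution

Fix $K$. Let $L^{[K]}$ and $U^{[K]}$ be $L$ and $L^{-1}$ truncated after order $N^{-K}$. Put $Y=L^{[K]}F$ and $t^*=(2\pi j/n)_{j\le n}$. On the convex set $\mathcal T$ define
$$\Theta_m(t)=\int_{t^*}^t\sum_{1\le\ell<K}N^{-\ell}\omega_\ell(m),\qquad c_N(m)=\frac{Y_m(t^*)}{\mathcal E_m(t^*)}.$$
Let $\mathbf 1_m$ be the sequence with entry one at $m$ and zero elsewhere.

**Proposition 9.** *Let $A>0$, $M\ge M_0(A)$ and $K\ge K_0(A,M)$. Uniformly for $\Delta\ge1$,*
$$F=\sum_{|m|\le M}c_N(m)\,\mathcal E_me^{\Theta_m}\,U^{[K]}\mathbf 1_m+\mathcal O(B\Delta^{-A}).\tag{5.1}$$
*For $|m|\le M$ we also have $c_N(m)=O(B)$ and $\Theta_m=O(1/\Delta)$.*

*Proof.* We have $(1+|c_{jk}|)/N\le C/\Delta$. So an element of $N^{-\ell}\mathcal R_\ell$ maps $\mathcal O(\delta)$ to $\mathcal O(\delta\Delta^{-\ell})$. By Proposition 6,
$$Y=\mathcal O(B),\qquad F=U^{[K]}Y+\mathcal O(B\Delta^{-K}).\tag{5.2}$$
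In particular $c_N(m)=O(B)$.

For a tangent vector $v$ at $t$, put $\|v\|=\max_{j<k}|v_j-v_k|/|u_j-u_k|$. Truncating the identity of Lemma 8 leaves a finite sum of terms in $N^{-\ell}\mathcal M_\ell$ with $\ell\ge K$. Hence
$$\mathcal E_me^{\Theta_m}\,\partial_v\Big(\frac{Y_m}{\mathcal E_me^{\Theta_m}}\Big)=\mathcal O(B\Delta^{-K}\|v\|).\tag{5.3}$$
We also have
$$\big|\partial_v\log|\mathcal E_m|\big|\le C(1+|m|)^2\|v\|,\qquad|\partial_v\Theta_m|\le C_K(1+|m|)^{C_K}\Delta^{-1}\|v\|.\tag{5.4}$$
Put $\epsilon=1/(2C_K)$. We treat three ranges of $m$.

*Very high modes: $|m|>\max(M,\Delta^\epsilon)$.* Here $Y=\mathcal O(B)$ already gives $Y_m=\mathcal O(B\Delta^{-A})$.

*High modes: $M<|m|\le\Delta^\epsilon$.* We integrate (5.3) along a Möbius flow on which $|\mathcal E_m|$ grows quickly. Choose $\vartheta$ at distance at least $\pi/(2n)$ from every $t_j$ modulo $\pi$. Adding $\pi$ if necessary, we may assume $\sum_j m_j^2\cos(t_j-\vartheta)\ge0$.

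Let $\dot t_j=-\sin(t_j-\vartheta)$ and $\tau_j(s)=\cos(t_j(s)-\vartheta)$. The flow preserves $\mathcal T$, and
$$\|\dot t\|\le1,\qquad\dot\tau_j=1-\tau_j^2,\qquad\frac d{ds}\log|u_j-u_k|=-\frac{\tau_j+\tau_k}2.$$
In particular $\Delta(s)\ge e^{-s}\Delta$ and $\tau_j(s)-\tau_j(0)\ge c\min(s,1)$. Since $-p_j^mq_k^m=m_jm_k+O(|m|)$ and $\sum_j m_j=0$,
$$\frac d{ds}\log|\mathcal E_m|=\frac1\kappa\sum_jm_j^2\tau_j+O(|m|)\ge c|m|^2\min(s,1)-C|m|.$$
These constants do not depend on $m$, $M$ or $K$. If $M\ge M_0(A)$, integration gives
$$\log\frac{|\mathcal E_m(t(s))|}{|\mathcal E_m(t)|}\ge\frac c4|m|^2\min(s^2,s)-C\ge2As-C'.$$
Stop the flow at $s_1=\frac12\log\Delta$. By (5.4), $\Theta_m$ varies by $O(1)$ up to that time. Integrating (5.3) gives, for every $r$,
$$|Y_m(t)|\le C_rB(1+|m|)^{-r}\Big(e^{-2As_1}+\int_0^{s_1}(e^{-s}\Delta)^{-K}ds\Big).$$
So $Y_m=\mathcal O(B\Delta^{-A})$ when $K\ge2A$.

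*Low modes: $|m|\le M$.* Use the segment $t(s)=(1-s)t+st^*$. Along it,
$$\Delta(s)\ge\Delta,\qquad\Delta(s)\asymp\Delta+sN,\qquad\|\dot t\|\le CN/\Delta(s).$$
By (5.4), $\Theta_m=O(1/\Delta)$ and $|\mathcal E_m(t)/\mathcal E_m(t(s))|\le C(\Delta(s)/\Delta)^{C_M}$, with $C_M$ independent of $K$. For $K>C_M$, (5.3) gives
$$|Y_m-c_N(m)\mathcal E_me^{\Theta_m}|\le CB\int_0^1\Big(\frac{\Delta(s)}\Delta\Big)^{C_M}\frac{N\,ds}{\Delta(s)^{K+1}}\le CB\Delta^{-K}.$$

Substituting the three estimates into (5.2) proves (5.1). ∎

## 6. The constants

**Proposition 10.** *For fixed $m$ and all sufficiently large $K$,*
$$c_N(m)=N^{\sigma_m}\Big(\prod_j\mathsf c(p_j^m,q_j^m)+O(1/N)\Big).$$

*Proof.* Fix $\phi\in C_c^\infty(\mathcal T)$ with integral one. Define the holomorphic function
$$I_N(p,q)=\int\phi\,F_0/\mathcal E_0\,dt.$$

**Step 1: reduction to $I_N$.** On $\operatorname{supp}\phi$ we have $\Delta\asymp N$. There $\Theta_m$ and each entry of $U^{[K]}-1$ are $O(1/N)$, together with all their derivatives. Also, $\mathcal E_{m'}/\mathcal E_m$ equals $e^{iN(m'-m)\cdot t}$ times a smooth function independent of $N$.

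Integrate (5.1) against $\phi/\mathcal E_m$. Repeated integration by parts removes the terms $m'\ne m$. For fixed $r$ and $|m|\le M$ we get
$$\int\phi\,F_r/\mathcal E_m\,dt=c_N(m)\big(\delta_{rm}+O(1/N)\big)+O(BN^{-A}).\tag{6.1}$$
By its definition, $c_N(m)$ changes by $O(BN^{-K})$ when $K$ is increased. So we may use (6.1) with larger $A$, $M$ and $K$. Taking $r=m$ and using (2.5) gives
$$c_N(m)=\big(1+O(1/N)\big)I_N(p^m,q^m)+O(BN^{-K}).\tag{6.2}$$
Since $B$ is a fixed power of $N$, the case $m=0$ gives, for fixed $r\neq0$ and every $A$,
$$\int\phi\,F_r/\mathcal E_0\,dt=O\big(|I_N|/N+N^{-A}\big).\tag{6.3}$$

**Step 2: existence of a limit.** By (2.2),
$$F_0^{(N+1)}=\mathbb E\Big[W\prod_j(1+\bar\alpha_Nb_j)^{p_j}(1+\alpha_N\bar b_j)^{q_j}\Big].$$
Expand the product to high order in $\alpha_N,\bar\alpha_N$. It is bounded by $C(1-|\alpha_N|)^{-n}$, so the event $|\alpha_N|>\frac12$ contributes an exponentially small amount. We have $\mathbb E|\alpha_N|^2=1/(1+\kappa N)$ and $\mathbb E|\alpha_N|^{2\ell}=O(N^{-\ell})$. By rotation invariance of $\alpha_N$,
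$$F_0^{(N+1)}=F_0+\frac1{\kappa N}\sum_{j,k}p_jq_kF_{e_j-e_k}+\sum_r\gamma_{r,N}F_r+O(N^{-A}).$$
The last sum is finite, and its coefficients $\gamma_{r,N}=O(N^{-2})$ do not depend on $t$. By (6.3),
$$I_{N+1}=\big(1+\sigma_0/N+O(N^{-2})\big)I_N+O(N^{-A}).$$
For large $A$, the sequence $\tilde I_N=N^{-\sigma_0}I_N$ therefore satisfies $|\tilde I_{N+1}-\tilde I_N|\le CN^{-2}(1+|\tilde I_N|)$. Hence
$$I_N=N^{\sigma_0}\big(\mathsf C(p,q)+O(1/N)\big)$$
locally uniformly on $\mathcal D$, with $\mathsf C$ holomorphic.

By (6.2), it remains to show that $\mathsf C(p,q)=\prod_j\mathsf c(p_j,q_j)$. A holomorphic function on $\mathcal D$ is determined by its values at $(p,\bar p)$ for $p$ in an open set. So we may assume
$$q=\bar p,\qquad|\operatorname{Im}p_j|\le\operatorname{Re}p_j\le\tfrac12.\tag{6.4}$$

**Step 3: interpolation in the tilt.** Under (6.4) we have $W>0$. Since $\mathbb E\log P(u)=0$, Jensen's inequality gives $\mathbb EW\ge1$. Let $\langle\cdot\rangle=\mathbb E[W\,\cdot\,]/\mathbb EW$, and let $\langle\cdot\rangle_j$ be the tilt by the $j$-th factor of $W$ alone. We claim that, uniformly under (6.4) and on $\operatorname{supp}\phi$,
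$$\langle\log P(u_j)\rangle=\langle\log P(u_j)\rangle_j-\frac1\kappa\sum_{k\ne j}q_k\log(1-u_j\bar u_k)+o(1).\tag{6.5}$$
Assume this for now. We have
$$\frac d{ds}\log F_0(sp,s\bar p)=2\operatorname{Re}\sum_j p_j\langle\log P(u_j)\rangle,$$
where the tilt has parameters $sp$. Integrating over $s\in[0,1]$ gives
$$F_0=(1+o(1))\,\mathcal E_0\prod_j\mathbb E\,P(u_j)^{p_j}\overline{P(u_j)}^{\,q_j}.$$
By (2.4), this identifies $\mathsf C$.

**Step 4: proof of (6.5).** Take $j=1$. Integrate (3.2) along the radius to $u_1$. Passing to the endpoint is justified by $|\log P(ru)|\le|\log P(u)|+CN$. We get
$$\kappa\langle\log P(u_1)\rangle=\sum_kq_k\int_0^1\frac{u_k\langle b(ru_1)\bar b_k\rangle/r-u_1}{ru_1-u_k}\,dr.\tag{6.6}$$
By (2.2), $|b^{(N+1)}(z)|\le|z|\,(|\alpha_N|+|b^{(N)}(z)|)$. So for fixed $r<1$ and $\delta>0$, the event $|b(ru_1)|>\delta$ has exponentially small probability. By Lemma 3, $\langle|b(ru_1)|\rangle\to0$ uniformly. Since $|b(z)|\le|z|$, dominated convergence shows that the term $k\ne1$ in (6.6) equals $-q_k\log(1-u_1\bar u_k)+o(1)$.

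For the term $k=1$, set
$$G_\ell(r)=r^{-\ell}\big\langle(b(ru_1)\bar b_1)^\ell\big\rangle.$$
Let $h_\ell$ be $G_\ell$ minus the same quantity under $\langle\cdot\rangle_1$. Then $|h_\ell|\le2$, $h_0=0$, and $h_\ell=0$ at $r=1$. We must show that
$$\int_0^1\frac{|h_1|}{1-r}\,dr\to0.\tag{6.7}$$

Apply (3.1) with an extra point $u_0=z$, exponents $p_0=q_0=0$, and $m=\ell(e_0-e_1)$ with $\ell\ge1$. Only nonnegative powers of $b(z)$ occur in the equation for $j=0$. Its integrated form is thus an identity, valid on a boundary arc, between functions holomorphic in the disc and continuous up to that arc. It therefore holds in the disc.

Put $z=ru_1$ and $r=e^{-y}$. The terms $k\ge2$ are $O(\ell r^\ell\,\mathbb EW)$. We obtain
$$\partial_yG_\ell=-(N-1)\ell G_\ell+\frac{\ell\big[r(\ell-q_1)(G_{\ell+1}-G_\ell)+(\ell+p_1)(G_{\ell-1}-G_\ell)\big]}{\kappa(1-r)}+\varepsilon_\ell,$$
with $|\varepsilon_\ell|\le C_1\ell$. Under $\langle\cdot\rangle_1$ the same equation holds with $\varepsilon_\ell=0$. So $h_\ell$ also satisfies the displayed equation.

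We now use a maximum principle. Suppose that, at some $y>0$, the index $\ell$ maximizes $|h_\ell|/\ell$, with value $v>0$. With $a=\operatorname{Re}p_1$,
$$\frac{\partial_y|h_\ell|}\ell\le-(N-1)\ell v+\frac{v\,(rD_++D_-)}{\kappa(1-r)}+C_1,$$
where
$$D_+=(\ell+1)|\ell-q_1|-\ell(\ell-a)\ge0,\qquad D_-=(\ell-1)|\ell+p_1|-\ell(\ell+a).$$
By (6.4), $|\ell-q_1|\le\ell-a+a^2/\ell$ and $|\ell+p_1|\le\ell+a+a^2/\ell$. So $rD_++D_-\le-2a+2a^2\le0$, and
$$\partial_y|h_\ell|/\ell\le C_1-(N-1)v.\tag{6.8}$$

Consider the functions $|h_\ell|/\ell$ and $|h_\ell|/\ell-C_1y$ for $\ell\ge1$ and $0\le y\le y_0$. Since $|h_\ell|\le2$, a positive supremum of either is attained. At the maximum we have $y>0$, and the $y$-derivative is nonnegative. By (6.8), the first supremum is at most $C_1/(N-1)$, and the second cannot be positive. Thus
$$|h_1|\le C_1\min\big(y,1/(N-1)\big).$$
The integral in (6.7) is therefore $O(N^{-1}\log N)$. ∎

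## 7. Proofs of the theorems

**Proof of Theorem 2.** Here $\Delta\asymp N$. Insert (5.1) and Proposition 10 into the first formula of (4.2). The coefficients in that formula are bounded, being Fourier coefficients of an integrable function. We get
$$\mathbb EW_X=\sum_{|m|\le M}N^{\sigma_m}\mathcal E_m\Big(\prod_j\mathsf M(p_j^m,q_j^m)+O(1/N)\Big)+O(BN^{-A}).$$
Since $\operatorname{Re}\sigma_m\to-\infty$ as $|m|\to\infty$, taking $A$ and $M$ large proves the theorem. ∎

**Proof of Theorem 1.** Take $p=q=0$, so that $B=1$ and $\sigma_m=-|m|^2/\kappa$. Given $A$, choose $M$ and then $K$ large. Put $t=2\pi x/N$. We let $N\to\infty$ in each term of (5.1), locally uniformly in $x$. Note that $\Delta\to2\pi\Delta(x)$ and $c_{jk}/N\to1/(\pi x_{jk})$.

*Amplitudes.* For integers $k\ge0$ we have $\mu_r(\mp k,\pm k)=\prod_{l=1}^k\frac{\kappa r-l+1}{\kappa r+l}$. Multiplying over $r$ gives $\mathsf c(\mp k,\pm k)=\mathsf a_k$. Since $2\sum_{j<k}m_jm_k=-|m|^2$, Proposition 10 gives
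$$c_N(m)\mathcal E_m(t)\to\mathcal E_m^\infty(x)\prod_j\mathsf a_{m_j},\qquad \mathcal E_m^\infty(x)=e^{2\pi im\cdot x}\prod_{j<k}|2\pi x_{jk}|^{4m_jm_k/\beta}.$$
To bound $\mathcal E_m^\infty$ we use Onsager's smearing argument. Spread the charge $m_j$ uniformly over the circle of radius $\Delta(x)/2$ about $x_j$ in the plane. The resulting neutral measure has nonnegative logarithmic energy, which means
$$\sum_{j\ne k}m_jm_k\log|x_{jk}|+|m|^2\log(\Delta(x)/2)\le0.$$
Hence $|\mathcal E_m^\infty|\le\Delta(x)^{-2|m|^2/\beta}$.

*Corrections.* Each matrix entry of an element of $N^{-\ell}\mathcal R_\ell$ tends to a homogeneous polynomial of degree $\ell$ in the $1/x_{jk}$. Likewise, for $\ell\ge1$,
$$N^{-\ell}\omega_\ell(m)\to\sum_{j<k}\gamma^{(\ell)}_{jk}\,\frac{\mathrm dx_{jk}}{x_{jk}},$$
where the $\gamma^{(\ell)}_{jk}$ are such polynomials. This form is closed and homogeneous of degree $-\ell$. By Euler's identity it equals $\mathrm d\theta_{m,\ell}$, where $\theta_{m,\ell}=-\ell^{-1}\sum_{j<k}\gamma_{jk}^{(\ell)}$.

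Parametrize the segment from $t$ to $t^*$ by $\tau=sN$. In the variables $x$ it tends to the ray $x+\tau(j/n)_j$, along which $\theta_{m,\ell}\to0$. The integrand defining $\Theta_m$ is $O((1+\tau)^{-2})$. By dominated convergence, $\Theta_m\to\sum_{1\le\ell<K}\theta_{m,\ell}(x)$. Expanding the exponential gives
$$\lim_{N\to\infty}e^{\Theta_m}U^{[K]}\mathbf 1_m=\sum_{\ell<K}V_{m,\ell}(x)+\mathcal O(\Delta(x)^{-K}).$$
Here $V_{m,0}=\mathbf 1_m$. Each $V_{m,\ell}$ is a finitely supported sequence, independent of $K$, whose entries are homogeneous polynomials of degree $\ell$ in the $1/x_{jk}$. Define $R_{m,\ell}$ as the sum of its entries.

*Passage to Sine$_\beta$.* For every $k$, the joint density gives
$$\rho_{k,N}(x)\le\frac{Z_{N-k}}{Z_N}\prod_{j<l}|u_j-u_l|^\beta\;\mathbb E\prod_{j\le k}|X^{(N-k)}(u_j)|^\beta\le C_k\prod_{j<l}|x_{jl}|^\beta.$$
Indeed $Z_{N-k}/Z_N=O(N^{-\kappa k})$, and the expectation is $O(N^{\kappa k^2})$ by Hölder's inequality, $|X|\le2|P|$ and (2.4). So all moments of local particle counts are bounded in $N$. Convergence in law then implies that $\rho_{n,N}\,dx\to\rho_n\,dx$ vaguely.

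Sum the entries of (5.1) and use (4.2). The error is $O(\Delta^{-A})$ uniformly in large $N$, so it passes to the limit:
$$\rho_n(x)=\sum_{|m|\le M}\sum_{\ell<K}\mathcal E_m^\infty(x)R_{m,\ell}(x)\prod_j\mathsf a_{m_j}+O(\Delta(x)^{-A}).$$
This holds almost everywhere, and then everywhere by continuity. The term $(m,\ell)$ is $O(\Delta(x)^{-2|m|^2/\beta-\ell})$. Discarding the terms with $2|m|^2/\beta+\ell\ge A$ proves the theorem. ∎

**Computing the coefficients.** Take the same limit in each order of Lemma 8. It shows that $\mathcal E_m^\infty\sum_\ell V_{m,\ell}$ is a formal solution of
$$\partial_{x_j}F_r=2\pi ir_jF_r+\frac2\beta\sum_{k\ne j}\frac{r_jr_k}{x_{jk}}\big(2F_r-F_{r+e_j-e_k}-F_{r-e_j+e_k}\big).\tag{7.1}$$
For $r\ne m$, any equation with $r_j\ne m_j$ expresses $V_{m,\ell}(r)$ in terms of $V_{m,\ell-1}$. Euler's identity gives the remaining entry:
$$V_{m,\ell}(m)=\frac2{\beta\ell}\sum_{j\ne k}m_jm_k\,V_{m,\ell}(m+e_j-e_k).$$
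For example, $V_{m,1}(m+e_j-e_k)=(m_j+1)(m_k-1)/(i\pi\beta x_{jk})$. Therefore
$$R_{m,1}=\frac{2i}{\pi\beta}\sum_{j<k}\Big(1+\frac{2m_jm_k}\beta\Big)\frac{m_j-m_k}{x_{jk}}.$$
For $n=2$, the entries of $V_{0,2}$ are $(2-\kappa)/(\pi\beta x_{12})^2$ at $\pm(1,-1)$ and $-2/(\pi\beta x_{12})^2$ at $\pm(2,-2)$. So $R_{0,2}=-1/(\pi^2\beta x_{12}^2)$. These values give (1.1).
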